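\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\def\dfn#1{{\textbf{#1}}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\YY}{\mathcal{Y}}
\newcommand{\act}{\mathcal{A}}
\newcommand{\Ham}{\operatorname{Ham}}
\newcommand{\Sym}{\operatorname{Sym}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title{Free Groups in the Hofer Geometry of Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the Hamiltonian diffeomorphism group of every compact surface contains a free group on which Hofer's norm is equivalent to the conjugation-invariant word norm. The group may be chosen so that its elements move a given separating circle by comparable distances. It follows that the asymptotic cone of the Hamiltonian group contains a non-abelian free group for every compact surface, including the sphere and the torus. It also follows that the Hamiltonian orbit of every embedded circle, however small, has infinite Hofer diameter. The proof bounds the number of times that a Floer strip meets the orbifold locus of a symmetric product, and then reads a word in the free group from the resulting mapping class.
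\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Two questions have guided much of the work on the large-scale Hofer geometry of surfaces. The first asks how much of the non-commutativity of the Hamiltonian group survives at large scales. The second asks how far a Hamiltonian diffeomorphism can move an embedded circle. Both are hardest when the fundamental group of the surface offers no help. This paper treats the two questions with a single construction, which applies to every compact surface.

The first question is usually phrased in terms of the asymptotic cone of the Hamiltonian group, which is itself a group. Alvarez-Gavela et al.\ \cite{ten} showed that the cone contains a free group of rank two for closed surfaces of genus at least four, and Chor \cite{chor} extended this to genus two and three. Khanevsky \cite{kh:comm} found commutators of arbitrarily large Hofer norm in positive genus, in partial answer to a question of McDuff and Polterovich. To our knowledge, the existence of a free subgroup has remained open for the sphere and the torus, and on the sphere it has not been known whether the cone is abelian. The quasi-flats constructed on the sphere in \cite{cghs, ps:config} come from commuting flows, and the quasimorphisms of \cite{cghmss}, like all quasimorphisms, are bounded on commutators.

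The best-known case of the second question is the equator conjecture, which asserts that the space of equators in the sphere has infinite Hofer diameter. Khanevsky \cite{kh:diam} proved the analogous statement for diameters of a disc. Serraille and Trifa \cite{st} and Jia and Webb \cite{jw} constructed quasimorphisms vanishing on the stabilizer of an equator, and Polterovich and Shelukhin \cite{ps:equator} recently proved the conjecture. A small contractible circle presents a different difficulty, as it is displaceable and has no Floer homology of its own. Indeed, Usher \cite{usher} observed that the orbit of a circle in the plane has \emph{finite} diameter. The quasimorphisms of \cite{jw} can be made to vanish on the stabilizer of a small circle, but they are not known to be Lipschitz in Hofer's metric.

To state our results, let $(\Sigma,\omega)$ be a compact connected surface with an area form. We allow $\Sigma$ to have boundary, in which case Hamiltonians are required to vanish near it. Set
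\[ \|H\|=\int_0^1 (\max H_t-\min H_t)\,dt. \]
The \dfn{Hofer norm} $\|\psi\|$ of $\psi\in\Ham(\Sigma)$ is the infimum of $\|H\|$ over the Hamiltonians that generate $\psi$. The Hamiltonian orbit of an embedded circle in the interior of $\Sigma$ carries the distance
\[ \delta(L_0,L_1)=\inf\{\|\psi\| : \psi(L_0)=L_1\}. \]
Let $F_r$ be the free group on $x_1,\ldots,x_r$. The \dfn{conjugation-invariant word norm} $|w|$ of $w \in F_r$ is the least number of conjugates of the letters $x_i^{\pm1}$ whose product is $w$. Every conjugation-invariant norm on $F_r$ is bounded above by a multiple of this one. Our main theorem says that Hofer's norm attains this bound.

\begin{thm}\label{thm:main}
Let $L$ be a separating embedded circle in the interior of $\Sigma$, and let $r\geq1$. There are a homomorphism $\rho:F_r\to\Ham(\Sigma)$ and a constant $C>0$ such that, for every $w\in F_r$,
\[ C^{-1}|w| \;\leq\; \delta\bigl(L,\rho(w)(L)\bigr) \;\leq\; \|\rho(w)\| \;\leq\; C|w|. \]
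\end{thm}

Every surface contains a separating circle, namely the boundary of a small disc. Theorem~\ref{thm:main} therefore leads to answers to both questions on all compact surfaces.

\begin{thm}\label{thm:cone}
There are $a,b\in\Ham(\Sigma)$ such that, for every nontrivial $w\in F_2$, the Hofer norm of $w(a^j,b^j)$ grows linearly in $j$. In particular, commutators in $\Ham(\Sigma)$ have unbounded Hofer norm, and the asymptotic cone of $\Ham(\Sigma)$ contains a free group of rank two.
\end{thm}

\begin{thm}\label{thm:diam}
The Hamiltonian orbit of every embedded circle in the interior of $\Sigma$ has infinite diameter with respect to $\delta$.
\end{thm}

Our approach has a parallel in the work of Licata and Sabloff on Legendrian knots in Seifert fibered spaces \cite[Section 3]{ls}. They attach an integer, the \emph{defect}, to a smooth disc mapping to the base orbifold. The defect has two descriptions: it is a topological obstruction, and it is a signed sum of chord lengths plus an area term whose sign is known. Comparing the two bounds the obstruction by the lengths. Our orbifold is a symmetric product of the surface, and our defect is the obstruction to keeping a Floer strip away from the singular locus. The same comparison bounds it by Hofer's norm. Whereas the differential of \cite{ls} retains only discs of defect zero, we allow every value and interpret the defect as a number of half twists.

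Several ingredients come from earlier work. The Floer theory is that of Cristofaro-Gardiner, Humili\`ere, Mak, Seyfaddini, and Smith \cite{cghmss}. Morabito \cite{morabito}, Chen \cite{chen}, and Morabito and Trifa \cite{mt} used it to relate Hofer's norm to the braids of link-preserving maps. Polterovich and Shelukhin \cite[Section 7]{ps:equator} bound the Hofer distance from below by the change in a numerical invariant of chords between the two ends of a path. That argument suggested Proposition~\ref{prop:short} below, and we claim no priority for its mechanism. The new element is a map from a mapping class group to $F_r$ which detects commutators and is trivial on the stabilizer of $L$, in every genus. It is a non-commutative counting function in the spirit of \cite{brooks, fk, ho}, built from the projections of \cite{bbf, bbfs}.

Section~\ref{sec:links} constructs a link adapted to $L$ and describes the symmetric product. In Section~\ref{sec:strips}, we define the defect and estimate it. Section~\ref{sec:word} defines $\rho$ and the map to $F_r$, states two theorems about them, and deduces Theorem~\ref{thm:main}. Theorems~\ref{thm:cone} and \ref{thm:diam} are proved in Section~\ref{sec:ex}. The two theorems of Section~\ref{sec:word} are combinatorial, and their proofs are deferred to Sections~\ref{sec:quasi} and \ref{sec:inverse}.

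\section{Monotone Links on Surfaces}\label{sec:links}

We take for granted the basic facts about Hamiltonian isotopies and mapping class groups found in \cite{ms} and \cite{fm}. Rescale $\omega$ so that $\Sigma$ has area $1$, and fix a separating circle $L$.

\subsection{Links Adapted to a Separating Circle}

Let $\Lambda$ be a union of $k$ disjoint circles in a closed surface $S$. The closures of the components of $S\setminus\Lambda$ are the \dfn{regions} of $\Lambda$.

\begin{defn}[\cite{cghmss}]
The link $\Lambda$ is \dfn{$\eta$-monotone} if every region is a planar surface and the number
\[ \operatorname{Area}(R)+2\eta\,\bigl(\#\pi_0(\partial R)-1\bigr) \]
is the same for all regions $R$.
\end{defn}

It will be essential that $\eta$ is strictly positive and that $\Lambda$ avoids $L$. Let $g$ be the genus of $\Sigma$.

\begin{lem}\label{lem:link}
There are a closed surface $S$, obtained by capping the boundary circles of $\Sigma$ with discs, a number $\eta>0$, and an $\eta$-monotone link $\Lambda\subset S$ with the following properties.
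\begin{enumerate}
\item $\Lambda$ is the boundary of a disjoint union of closed discs and of $g$ closed annuli with non-separating cores.
\item These discs and annuli lie in the interior of $\Sigma$ and miss $L$.
\item At least four of the discs lie on each side of $L$.
\end{enumerate}
\end{lem}

\begin{proof}
Let the two sides of $L$ have areas $a_1,a_2$ and genera $g_1,g_2$. Choose an integer $\nu$ such that $\nu a_1\notin\zz$ and $\nu_j=\lfloor \nu a_j\rfloor\geq g_j+4$ for $j=1,2$. Then $\nu_1+\nu_2=\nu-1$, and we may choose $B>1/\nu$ with $\nu_jB<a_j$ for both $j$. Attach caps of total area $\kappa<\nu B-1$, where $\kappa=0$ if $\Sigma$ is closed. Set
\[ k=\nu-1+g, \qquad \eta=\frac{\nu B-1-\kappa}{2(g+k-1)}. \]
Since $(\nu-1)B<1$, we have $0<2\eta<B$.

On the $j$th side of $L$, choose $g_j$ annuli whose complement in that side is connected and planar, and choose $\nu_j-g_j$ discs in this complement. Because $\nu_jB<a_j$, Moser's theorem allows us to give each annulus area $B-2\eta$ and each disc area $B$. The resulting link has $k$ components. The one remaining region is planar, has $k$ boundary circles, and has area
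\[ 1+\kappa-(\nu-1)B+2g\eta=B-2\eta(k-1). \]
Thus the quantity in the definition equals $B$ for every region.
\end{proof}

We fix these choices, and we regard $\Ham(\Sigma)$ as a subgroup of $\Ham(S)$ by extending Hamiltonians by zero.

Let $N_1,\ldots,N_k$ be thin open annular neighborhoods of the components of $\Lambda$, whose closures are disjoint from each other, from $L$, and from the caps. Write $N$ for their union. An \dfn{enlarged} disc or annulus is one of the discs or annuli of Lemma~\ref{lem:link}, together with the closures of the adjacent $N_i$. A \dfn{slide} is a diffeomorphism of $S$ which is joined to the identity by an isotopy with compact support in $N$. Every slide fixes $L$ pointwise.

\subsection{The Symmetric Product as an Orbifold}\label{ssec:sym}

Let $M=\Sym^k(S)$ be the quotient of $S^k$ by the symmetric group. The singular locus of this orbifold is the \dfn{diagonal} $\Delta$, which consists of the tuples with a repeated entry. A complex structure on $S$ induces a complex manifold structure $J_M$ on $M$, in which $\Delta$ is a hypersurface.

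The product form on $S^k$ descends to a K\"ahler form $\omega_M$ on $M\setminus\Delta$. It extends over $\Delta$ as a closed positive current, so it assigns an area to every surface whose boundary avoids $\Delta$; see \cite{cghmss}. The product of the components of $\Lambda$ is a Lagrangian torus $\LL\subset M\setminus\Delta$, and
\[ \mathbf N=N_1\times\cdots\times N_k \]
is a neighborhood of $\LL$ in $M\setminus\Delta$. Every path in $\mathbf N$ is traced out by an isotopy of $S$ through slides.

Choose one \dfn{marked point} on each component of $\Lambda$, and let $P\in\LL$ be the set of marked points. Let $G$ be the group of isotopy classes of orientation-preserving diffeomorphisms of the pair $(S,P)$; these may permute $P$. A loop in $M\setminus\Delta$ based at $P$ is traced out by an isotopy of $S$, whose endpoint defines an element of $G$. This \dfn{point-pushing map} depends only on the homotopy class of the loop, and it takes concatenations to products. It takes a meridian of $\Delta$, at a point where exactly two entries coincide, to a \dfn{half twist} about an arc joining two marked points. We allow half twists of either handedness. Any two of them are conjugate in $G$, up to inversion. See \cite[Sections 1.3 and 9.1]{fm}.

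\section{Strips in the Symmetric Product}\label{sec:strips}

This section converts Hofer's norm into a count of half twists. It contains all of the Floer theory that we need.

\subsection{Admissible Strips}

A Hamiltonian $H$ on $S$, with flow $\phi^t_H$, determines the function
\[ \Sym(H)_t(p_1,\ldots,p_k)=\sum_i H_t(p_i) \]
on $M$. We use the convention $\omega(X_H,\cdot)=-dH$. A \dfn{chord} of $H$ is a path $x(t)=\phi_H^t(x(0))$ in $M$, for $0\leq t\leq1$, with both ends on $\LL$. Chords avoid $\Delta$. We call $H$ \dfn{nondegenerate} if $\phi^1_H(\Lambda)$ is transverse to $\Lambda$.

A \dfn{capping} $\hat x$ is a homotopy from a fixed constant path to $x$, through paths with ends on $\LL$. The \dfn{action} of a capped chord is
\begin{equation}\label{eq:action}
\act_H(x,\hat x)=\int_0^1\Sym(H)_t(x(t))\,dt-\int\hat x^*\omega_M-\eta\,(\hat x\cdot\Delta).
\end{equation}
Cappings of $x$ with the same action are identified.

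Let $H^0$ and $H^1$ be nondegenerate. Choose a function $\chi:M\to[0,1]$ which vanishes near $\Delta$ and equals $1$ near all of the tori $\phi^t_{H^i}(\LL)$. The smooth Hamiltonian $K^i=\chi\Sym(H^i)$ then has the same chords as $H^i$. Choose a nondecreasing function $\beta:\rr\to[0,1]$ which equals $0$ near $-\infty$ and $1$ near $+\infty$, and set
\[ K_{s,t}=(1-\beta(s))K^0_t+\beta(s)K^1_t. \]
Finally, let $J_{s,t}$ be almost complex structures which equal $J_M$ near $\Delta$, tame $\omega_M$ off $\Delta$, and do not depend on $s$ near either end of $\rr$.

\begin{defn}
An \dfn{admissible strip} from a chord $x$ of $H^0$ to a chord $y$ of $H^1$ is a finite-energy solution $u:\rr\times[0,1]\to M$ of
\[ \partial_su+J_{s,t}\bigl(\partial_tu-X_{K_{s,t}}\bigr)=0, \]
for some such choices, which has boundary on $\LL$, tends to $x$ as $s\to-\infty$, and tends to $y$ as $s\to+\infty$. The \dfn{defect} of $u$ is the intersection number
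\[ n(u)=u\cdot\Delta. \]
\end{defn}

Admissible strips are supplied by the following theorem. It summarizes the construction of the Floer complex, its unit, and its continuation maps in \cite[Section 6]{cghmss}, together with the Lipschitz property in \cite[Theorem 1.13]{cghmss}. We have adjusted the sign conventions, and our $c(H)$ is $k$ times the link spectral invariant of that paper.

\begin{thm}[\cite{cghmss}]\label{thm:floer}
Let $\Lambda$ be an $\eta$-monotone link in a closed surface. For each nondegenerate $H$, there are a chain complex $CF(H)$ and a homology class $e_H$. The elements of $CF(H)$ are linear combinations of capped chords with only finitely many terms above any action level, and the following statements hold.
\begin{enumerate}
\item Let $c(H)$ be the infimum, over the cycles representing $e_H$, of the largest action of a term. Then $c(H)$ is finite, and
\[ c(H^0)-c(H^1)\leq k\int_0^1\max(H^0_t-H^1_t)\,dt. \]
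\item There is a chain map $CF(H^0)\to CF(H^1)$ which takes $e_{H^0}$ to $e_{H^1}$ and is defined by counting admissible strips. In particular, $(y,\hat y)$ occurs in the image of $(x,\hat x)$ only if there is an admissible strip $u$ from $x$ to $y$ with $\hat y=\hat x\#u$.
\end{enumerate}
\end{thm}

\subsection{Two Descriptions of the Defect}

The first description is topological. We compactify a strip to a disc by adding its two limiting chords.

\begin{lem}\label{lem:top}
The defect of an admissible strip $u$ is non-negative, and the boundary loop of $u$ is a product of $n(u)$ meridians of $\Delta$ in $\pi_1(M\setminus\Delta)$.
\end{lem}

\begin{proof}
The boundary loop avoids $\Delta$, and $u$ is $J_M$-holomorphic near $u^{-1}(\Delta)$. By the identity theorem, the interior of $u^{-1}(\Delta)$ is closed, and hence it is empty. Thus $u^{-1}(\Delta)$ is finite, and each of its points has positive multiplicity.

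Near each such point, translate $u$ by a small generic vector in a holomorphic chart, and cut off the translation on an annulus that is mapped away from $\Delta$. The new disc meets $\Delta$ transversely and positively, and only where exactly two entries coincide. There are $n(u)$ intersection points, and the boundary loop is the product of the corresponding meridians.
\end{proof}

The second description is the analogue of the length formula for the defect in \cite{ls}.

\begin{lem}\label{lem:stokes}
Suppose that $H^0_t$ and $H^1_t$ have mean zero for each $t$. If $u$ is an admissible strip from $x$ to $y$ and $\hat y=\hat x\#u$, then
\[ \eta\, n(u)\leq \act_{H^0}(x,\hat x)-\act_{H^1}(y,\hat y)+k\int_0^1\max(H^1_t-H^0_t)\,dt. \]
\end{lem}

\begin{proof}
The energy $E(u)=\iint\omega_M(\partial_su,J_{s,t}\partial_su)\,ds\,dt$ is non-negative. Since $J_{s,t}\partial_su=\partial_tu-X_{K_{s,t}}$, we have
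\[ E(u)=\int u^*\omega_M+\int_0^1K^0_t(x)\,dt-\int_0^1K^1_t(y)\,dt+\iint(\partial_sK_{s,t})(u)\,ds\,dt. \]
Combining this with (\ref{eq:action}) gives
\[ \eta\, n(u)=\act_{H^0}(x,\hat x)-\act_{H^1}(y,\hat y)+\iint(\partial_sK_{s,t})(u)\,ds\,dt-E(u). \]
The normalization implies that $\max(H^1_t-H^0_t)\geq0$. Therefore
\[ \partial_sK_{s,t}=\beta'(s)\,\chi\,\Sym(H^1-H^0)_t\leq \beta'(s)\,k\max(H^1_t-H^0_t), \]
and the inequality follows.
\end{proof}

\subsection{Hofer's Norm and Half Twists}

We now compare the two descriptions. Note that the diffeomorphism in the next statement need not preserve $\Lambda$.

\begin{prop}\label{prop:short}
For every $\psi\in\Ham(\Sigma)$, there are slides $\sigma_0$ and $\sigma_1$ such that $\sigma_1\psi\sigma_0$ preserves $P$, and its class in $G$ is a product of at most $k\|\psi\|/\eta$ half twists.
\end{prop}

\begin{proof}
Fix $\epsilon>0$. Choose a nondegenerate $H^0$ which is supported in $N$ and satisfies $\|H^0\|<\epsilon$. By perturbing $\Lambda$ inside $N$, choose a nondegenerate $H^1$ with $\|H^1\|<\|\psi\|+\epsilon$ and $\phi^1_{H^1}=\psi\sigma$ for some slide $\sigma$. Subtract the mean values from $H^0_t$ and $H^1_t$; this changes neither the flows nor the norms.

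Represent $e_{H^0}$ by a cycle whose terms have action less than $c(H^0)+\epsilon$. Its image represents $e_{H^1}$, so it has a term of action at least $c(H^1)$. Theorem~\ref{thm:floer} therefore provides an admissible strip $u$ from $x$ to $y$, with $\hat y=\hat x\#u$, such that
\[ \act_{H^0}(x,\hat x)-\act_{H^1}(y,\hat y)\leq k\int_0^1\max(H^0_t-H^1_t)\,dt+\epsilon. \]
By Lemma~\ref{lem:stokes},
\[ \eta\, n(u)\leq k\|H^1-H^0\|+\epsilon\leq k\|\psi\|+(2k+1)\epsilon. \]
The defect is an integer, so $n(u)\leq k\|\psi\|/\eta$ once $\epsilon$ is small enough.

The flow of $H^0$ is supported in $N$, so the chord $x$ lies in $\mathbf N$. Hence the boundary of $u$ consists of $y$ and a path $\gamma$ in $\mathbf N$ from $y(1)$ to $y(0)$. Choose a path $\gamma_0$ in $\mathbf N$ from $P$ to $y(0)$. Let $\sigma'$ be the end of an isotopy through slides which traces out $\gamma_0$. Let $\sigma_1$ be the end of one which traces out $\gamma$ followed by the reverse of $\gamma_0$.

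Running the first of these isotopies, then the flow of $H^1$, and then the second isotopy traces out the boundary of $u$, based at $P$ by means of $\gamma_0$. The combined isotopy ends at $\sigma_1\psi\sigma\sigma'$. By Lemma~\ref{lem:top} and Section~\ref{ssec:sym}, the class of this diffeomorphism is a product of $n(u)$ half twists. Take $\sigma_0=\sigma\sigma'$.
\end{proof}

\section{The Word of a Mapping Class}\label{sec:word}

To apply Proposition~\ref{prop:short}, we need mapping classes that are not products of few half twists, even after multiplication by a class that preserves $L$. In this section, we construct such classes, together with a map $q:G\to F_r$ that certifies this property.

\subsection{The Subsurfaces}

Throughout, curves and subsurfaces are considered up to isotopy in $S\setminus P$. Remove from $S$ a thin open neighborhood of each enlarged annulus, and call the resulting planar surface $S_0$. Choose open discs $D$ and $D'$ with disjoint closures in the interior of $S_0$. Each should contain two enlarged discs, and its closure should miss the other enlarged discs and the caps. Set
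\[ Z=S_0\setminus D, \qquad Z'=S_0\setminus D'. \]

Let $\YY$ be the $G$-orbit of $Z$. It contains $Z'$, and $Z' \neq Z$. Every $Y\in\YY$ is connected and planar, and it contains at least six marked points. Each component of $S\setminus Y$ contains exactly two marked points and is either a disc or an annulus with non-separating core.

A multicurve \dfn{cuts} $Y$ if it cannot be isotoped off $Y$.

\begin{lem}\label{lem:cut}
Let $Y\in\YY$. Then $L$ cuts $Y$, and so does $\partial X$ for every $X\in\YY\setminus\{Y\}$.
\end{lem}

\begin{proof}
A circle in $S\setminus Y$ either is non-separating or bounds a disc with at most two marked points. Since $L$ separates and has at least four marked points on each side, it cuts $Y$.

Suppose that $\partial X$ does not cut $Y$. After an isotopy, $Y$ lies in a component of $S\setminus\partial X$, and a count of marked points shows that $Y\subset X$. The same count shows that $X\setminus Y$ has no marked points. Its Euler characteristic is zero, and none of its components is a disc because $\partial Y$ is essential. Thus it is a union of annuli. As $X$ is planar and $Y$ is connected, each annulus joins $\partial Y$ to $\partial X$. Hence $X=Y$.
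\end{proof}

A multicurve $\gamma$ that cuts $Y$ has a non-empty projection $\pi_Y(\gamma)$ to the curve graph of $Y$ \cite{mm2}. Write
\[ d^\pi_Y(\gamma,\gamma')=\operatorname{diam}\bigl(\pi_Y(\gamma)\cup\pi_Y(\gamma')\bigr). \]
This quantity satisfies the triangle inequality. It is also bounded, independently of $Y$, in terms of the intersection number of $\gamma$ and $\gamma'$. We abbreviate $\partial X$ to $X$ in this notation.

By Lemma~\ref{lem:cut}, any two distinct members of $\YY$ overlap. The projections of such a family satisfy the axioms of Bestvina, Bromberg, and Fujiwara \cite[Section 5]{bbf}, the main one being Behrstock's inequality \cite{behrstock}. Theorem 4.1 of \cite{bbfs} replaces these coarse axioms by exact ones, equivariantly. In our setting, the result is as follows.

\begin{thm}[\cite{bbf,bbfs}]\label{thm:proj}
There are a constant $\theta>0$ and functions $d_Y:(\YY\setminus\{Y\})^2\to[0,\infty)$, for $Y\in\YY$, such that $|d_Y-d^\pi_Y|\leq\theta$, such that $d_{hY}(hX,hW)=d_Y(X,W)$ for all $h\in G$, and such that:
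\begin{enumerate}
\item[(P1)] $d_Y$ is symmetric and satisfies the triangle inequality;
\item[(P2)] $d_Y(X,X)\leq\theta$;
\item[(P3)] if $d_Y(X,W)>\theta$, then $d_W(X,\cdot)=d_W(Y,\cdot)$;
\item[(P4)] for fixed $X$ and $W$, only finitely many $Y$ have $d_Y(X,W)>\theta$.
\end{enumerate}
\end{thm}

\subsection{The Itinerary}

Let $R$ be the supremum of $d^\pi_Y(Z',L)$ over $Y\in\YY\setminus\{Z'\}$. It is defined by Lemma~\ref{lem:cut}, and it is finite by the bound in terms of intersection numbers. Fix a threshold
\begin{equation}\label{eq:T}
T\geq 2R+2\theta \quad\text{with}\quad T\geq d_Y(Z,Z') \text{ for all } Y\neq Z,Z'.
\end{equation}
For $X,X'\in\YY$, let $\YY(X,X')$ be the finite set of $Y\neq X,X'$ with $d_Y(X,X')>T$. For distinct members $Y$ and $W$ of this set, write $Y<W$ if $d_Y(X,W)>\theta$. The next lemma is from \cite[Section 2]{bbfs}; we include its short proof.

\begin{lem}\label{lem:order}
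The relation $<$ is a total order on $\YY(X,X')$, and exchanging $X$ and $X'$ reverses it. If $Y<W$, then
\begin{equation}\label{eq:order}
d_W(Y,\cdot)=d_W(X,\cdot) \quad\text{and}\quad d_Y(W,\cdot)=d_Y(X',\cdot).
\end{equation}
\end{lem}

\begin{proof}
Suppose that $Y<W$. The first identity is (P3). It gives $d_W(X',Y)=d_W(X',X)>\theta$, so $W$ precedes $Y$ for the pair $(X',X)$, and (P3) gives the second identity. It also gives $d_W(X,Y)=d_W(X,X)\leq\theta$, so $W\not<Y$.

If $Y\not<W$, then $d_Y(X',W)>T-\theta\geq\theta$. Thus $Y$ precedes $W$ for the pair $(X',X)$, and $W<Y$ by the previous paragraph.

Finally, if $Y<W<V$, then $d_W(V,Y)=d_W(V,X)>\theta$. By (P3), $d_Y(X,V)=d_Y(X,W)>\theta$, so $Y<V$.
\end{proof}

\begin{defn}
Let $Y_1<\cdots<Y_l$ be the members of $\YY(X,X')$. The \dfn{itinerary} from $X$ to $X'$ is the sequence of real numbers
\[ I(X,X')=\bigl(d_{Y_1}(X,X'),\ldots,d_{Y_l}(X,X')\bigr). \]
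\end{defn}

Itineraries are $G$-invariant, $I(X,X)$ is empty, and $I(X',X)$ is the reverse of $I(X,X')$.

\subsection{The Homomorphism}\label{ssec:rho}

The image of $\rho$ will be built from two diffeomorphisms.

\begin{lem}\label{lem:ff}
There are $f,f'\in\Ham(\Sigma)$ which are the identity on $N$, are supported in $Z$ and $Z'$, respectively, and represent pseudo-Anosov classes of these marked subsurfaces.
\end{lem}

\begin{proof}
We construct $f$; the construction of $f'$ is the same. Let $U$ be the interior of $Z$ with the caps removed. Push one of the enlarged discs around a loop in $U$ which avoids the other enlarged discs and fills $Z$ relative to their marked points. This gives a diffeomorphism $f_0$, isotopic to the identity with compact support in $U$, which we may take to be the identity near every enlarged disc. Its class on the marked surface $Z$ is pseudo-Anosov by Kra's theorem \cite{kra}.

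The complement in $U$ of the enlarged discs is connected. Moser's argument on this complement makes $f_0$ area-preserving without changing its class. Moser's argument on $U$ then joins $f_0$ to the identity by a compactly supported symplectic isotopy.

The flux of this isotopy lies in $H^1_c(U;\rr)$. Since $U$ is planar, this group is spanned by the duals of circles parallel to the ends of $U$. We cancel the flux by composing with symplectic shears in thin annuli about these circles. The shears are isotopic to the identity inside the annuli, so they do not change the mapping class. An isotopy of zero flux is homotopic, relative to its ends, to a Hamiltonian one \cite[Chapter 10]{ms}. The result is therefore generated by a Hamiltonian with compact support in $U$.
\end{proof}

Since $fZ=Z$ and $f'Z'=Z'$, we may define
\[ \alpha(m)=d_Z(Z',f^mZ'), \qquad \alpha'(m)=d_{Z'}(Z,(f')^mZ) \]
for $m\in\zz$. These functions are even, by invariance and symmetry. They tend to infinity with $|m|$, because a pseudo-Anosov class has positive translation length on the curve graph \cite{mm1}.

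Choose an integer $p>0$ such that $\alpha(m)>T$ and $\alpha'(m)>T$ whenever $|m|\geq p$. Next, choose integers $m_i,n_i\geq p$, for $1\leq i\leq r$, such that the $2r$ numbers $\alpha'(m_i)$ and $\alpha(n_i)$ are pairwise distinct and are larger than all of
\begin{equation}\label{eq:small}
\alpha'(p),\ \alpha(p),\ \alpha(2p),\ \ldots,\ \alpha(2rp).
\end{equation}

\begin{defn}
The homomorphism $\rho:F_r\to\Ham(\Sigma)$ is given by
\[ \rho(x_i)=f^{ip}\,(f')^{m_i}\,f^{n_i}\,(f')^{p}\,f^{ip}. \]
\end{defn}

Each $\rho(w)$ is the identity on $N$. It therefore commutes with every slide and has a class $[\rho(w)]\in G$.

\subsection{The Word}

Define $\lambda:\rr^2\to F_r$ by
\[ \lambda\bigl(\alpha'(m_i),\alpha(n_i)\bigr)=x_i, \qquad \lambda\bigl(\alpha(n_i),\alpha'(m_i)\bigr)=x_i^{-1}, \]
and by $\lambda=1$ on all other pairs. For a finite sequence $I=(t_1,\ldots,t_l)$, set
\[ \lambda(I)=\lambda(t_1,t_2)\,\lambda(t_2,t_3)\cdots\lambda(t_{l-1},t_l), \]
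with $\lambda(I)=1$ if $l\leq1$. Reversing $I$ inverts $\lambda(I)$.

\begin{defn}
The \dfn{word} of a mapping class $h\in G$ is
\[ q(h)=\lambda\bigl(I(Z',hZ')\bigr)\in F_r. \]
\end{defn}

The itinerary $I(Z',h^{-1}Z')=I(hZ',Z')$ is the reverse of $I(Z',hZ')$, so $q(h^{-1})=q(h)^{-1}$. Our choice of threshold has the following consequence.

\begin{lem}\label{lem:stab}
If $s\in G$ preserves the isotopy class of $L$, then $q(s)=1$.
\end{lem}

\begin{proof}
For $Y\neq Z',sZ'$, we have
\[ d_Y(Z',sZ')\leq d^\pi_Y(Z',L)+d^\pi_Y(sL,sZ')+\theta\leq 2R+\theta\leq T. \]
Hence $I(Z',sZ')$ is empty.
\end{proof}

Although $q$ is not a homomorphism, it differs from one by a bounded amount in the conjugation-invariant norm.

\begin{thm}\label{thm:quasi}
For all $h,h'\in G$, we have $\bigl|q(h)\,q(h')\,q(hh')^{-1}\bigr|\leq12$.
\end{thm}

Moreover, it recovers a word from its image under $\rho$.

\begin{thm}\label{thm:inverse}
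For all $w\in F_r$, we have $q([\rho(w)])=w$.
\end{thm}

We prove these theorems in Sections~\ref{sec:quasi} and \ref{sec:inverse}. Granting them, we can prove the main result.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The middle inequality holds by definition. The last one holds with $C=\max_i\|\rho(x_i)\|$, since Hofer's norm is conjugation-invariant. It remains to show that
\begin{equation}\label{eq:main}
\delta\bigl(L,\rho(w)(L)\bigr)\geq\frac{\eta}{24k}\,|w|.
\end{equation}

We first bound the word of a half twist. Let $\tau$ be a half twist supported in $D'$, so that $\tau Z'=Z'$. Every half twist has the form $h\tau^{\pm1}h^{-1}$, and
\[ q(h\tau^{\pm1})\,q(h^{-1})=q(h)\,q(h)^{-1}=1. \]
Theorem~\ref{thm:quasi} gives $|q(h\tau^{\pm1}h^{-1})|\leq12$.

Now suppose that $\psi\in\Ham(\Sigma)$ satisfies $\psi(L)=\rho(w)(L)$. By Proposition~\ref{prop:short}, there are slides $\sigma_0,\sigma_1$ and half twists $\tau_1,\ldots,\tau_m$ with
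\[ [\sigma_1\psi\sigma_0]=\tau_1\cdots\tau_m, \qquad m\leq k\|\psi\|/\eta. \]
Consider the diffeomorphism
\[ \rho(w)^{-1}\,(\sigma_1\psi\sigma_0)=\sigma_1\,\bigl(\rho(w)^{-1}\psi\bigr)\,\sigma_0. \]
The left side shows that it preserves $P$, and the right side shows that it preserves $L$. If $s$ denotes its class, then
\[ [\rho(w)]=\tau_1\cdots\tau_m\,s^{-1}. \]
Theorem~\ref{thm:quasi} implies that $|q(hh')|\leq|q(h)|+|q(h')|+12$. We apply this $m$ times, and then use Theorem~\ref{thm:inverse} and Lemma~\ref{lem:stab}, to obtain
\[ |w|=\bigl|q([\rho(w)])\bigr|\leq\sum_{j=1}^m|q(\tau_j)|+|q(s^{-1})|+12m\leq24m. \]
Taking the infimum over $\psi$ proves (\ref{eq:main}).
\end{proof}

\section{Examples and Applications}\label{sec:ex}

We begin with a case in which the constant can be written down, and we then prove Theorems~\ref{thm:cone} and \ref{thm:diam}.

\subsection{A Small Circle on the Sphere}

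Let $L$ bound a disc of area $1/10$ in the sphere of area $1$. In Lemma~\ref{lem:link}, we may take $\nu=45$ and $B=0.0224$. The link bounds four discs on one side of $L$ and forty on the other, so $k=44$ and $\eta=1/10750$. Passing to the abelianization of $F_r$ shows that $|x_1^j|=|j|$. By (\ref{eq:main}),
\[ \delta\bigl(L,\rho(x_1)^j(L)\bigr)\geq\frac{|j|}{24\cdot44\cdot10750}. \]
Thus the iterates of one diffeomorphism carry $L$ away from itself at a linear rate, although $L$ can be displaced by a rotation.

\subsection{Asymptotic Cones}

Fix a non-principal ultrafilter on the positive integers. The \dfn{asymptotic cone} of $\Ham(\Sigma)$ is the group of sequences $(\psi_j)$ for which $\|\psi_j\|/j$ is bounded, modulo the normal subgroup of those for which $\|\psi_j\|/j$ has ultralimit zero.

\begin{proof}[Proof of Theorem~\ref{thm:cone}]
Apply Theorem~\ref{thm:main} with $r=2$ to the boundary of a small disc, and set $a=\rho(x_1)$ and $b=\rho(x_2)$. Fix $w\neq1$. The norm of $w(a^j,b^j)$ grows at most linearly, so we need a linear lower bound for $|w(x_1^j,x_2^j)|$.

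Give $SU(2)$ a bi-invariant Riemannian distance $d$, and choose $A_1=\exp\xi_1$ and $A_2=\exp\xi_2$ which freely generate a free subgroup. Let $\ell$ be the larger of the lengths of $\xi_1$ and $\xi_2$. The homomorphism $x_i\mapsto\exp(\xi_i/j)$ sends every conjugate of $x_i^{\pm1}$ to within $\ell/j$ of the identity, and it sends $w(x_1^j,x_2^j)$ to $w(A_1,A_2)\neq1$. Hence
\[ \|w(a^j,b^j)\|\geq C^{-1}\,|w(x_1^j,x_2^j)|\geq\frac{d\bigl(1,w(A_1,A_2)\bigr)}{C\ell}\;j. \]
In particular, the sequences $(a^j)$ and $(b^j)$ satisfy no relation in the asymptotic cone. Taking $w=[x_1,x_2]$ gives the statement about commutators.
\end{proof}

\subsection{Spaces of Circles}

Separating circles are covered by Theorem~\ref{thm:main}. The non-separating case follows from the covering argument of Lalonde and McDuff \cite{lm}. It is not new, and we include it only to complete the statement.

\begin{proof}[Proof of Theorem~\ref{thm:diam}]
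If $L$ separates, apply Theorem~\ref{thm:main} to the words $x_1^j$.

Otherwise, some circle in the interior of $\Sigma$ crosses $L$ exactly once. Choose an annular neighborhood $A$ of that circle, with coordinates $(x,y)$ such that $y$ is periodic, $\omega=dx\wedge dy$, and $L\cap A=\{y=0\}$. Let $\phi^t$ be the flow of a bump function of $x$ which rises from $0$ to $1$ and then falls back to $0$.

Cap off $\Sigma$ to obtain a closed surface of positive genus. Its universal cover is symplectomorphic to the standard plane. Let $\Pi$ be a half-plane bounded by a lift of $L$, and lift Hamiltonian diffeomorphisms by lifting their isotopies. A lift of $A$ that meets $\partial\Pi$ crosses it exactly once. Inside this lift, each of the sets $\tilde\phi^t(\Pi)\setminus\Pi$ and $\Pi\setminus\tilde\phi^t(\Pi)$ contains an open disc of area $t$.

Suppose that $\psi(L)=\phi^t(L)$. The boundaries of $\tilde\psi(\Pi)$ and $\tilde\phi^t(\Pi)$ are lifts of the same embedded circle, so they are equal or disjoint. Both lifted maps move points a bounded distance, and each side of $\partial\Pi$ contains points arbitrarily far from $\partial\Pi$. Hence the two half-planes are nested. If $\tilde\psi(\Pi)\supset\tilde\phi^t(\Pi)$, then $\tilde\psi$ displaces the first of the two discs. In the other case, it displaces the second.

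We may normalize a Hamiltonian generating $\psi$ to have mean zero, lift it, and cut it off outside a large compact set, without increasing its oscillation. The energy-capacity inequality in the plane \cite{hofer} now gives $\|\psi\|\geq t$.
\end{proof}

\begin{rem}
Usher's example in the plane shows that Theorem~\ref{thm:diam} fails without a finiteness hypothesis. In our proof, finite area enters through Lemma~\ref{lem:link}: the discs and annuli must leave uncovered less than the area of one more disc.
\end{rem}

\section{Proof that $q$ is Almost Multiplicative}\label{sec:quasi}

Theorem~\ref{thm:quasi} rests on the fact that the three itineraries of a triangle form a tripod, apart from a few terms at the center; compare \cite[Section 3]{bbfs} and \cite[Section 3]{ho}. We need the numerical entries along each leg to agree exactly, which is the reason for using Theorem~\ref{thm:proj}. Write $\overline{I}$ for the reverse of a sequence $I$.

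\begin{lem}[Tripod]\label{lem:tripod}
Let $X_1,X_2,X_3\in\YY$ be distinct. There are sequences $I_1,I_2,I_3$ such that, for $i\neq j$, the itinerary $I(X_i,X_j)$ is the concatenation of $I_i$, a sequence of at most three terms, and $\overline{I_j}$.
\end{lem}

\begin{proof}
Let $\{i,j,l\}=\{1,2,3\}$. Define $E_i$ to be the set of $Y\in\YY\setminus\{X_1,X_2,X_3\}$ such that
\[ d_Y(X_j,\cdot)=d_Y(X_l,\cdot) \quad\text{and}\quad d_Y(X_i,X_j)>T. \]
This definition is symmetric in $j$ and $l$. The set $E_i$ lies in both $\YY(X_i,X_j)$ and $\YY(X_i,X_l)$, and each of its members contributes the same number to the two itineraries. The two orders agree on $E_i$, since both are defined by the condition $d_Y(X_i,W)>\theta$. Let $I_i$ be the resulting sequence of numbers.

The sets $E_i$ and $E_j$ are disjoint, since a common member would satisfy
\[ d_Y(X_i,X_j)=d_Y(X_i,X_l)=d_Y(X_l,X_l)\leq\theta. \]

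We claim the following:
\begin{itemize}
\item[$(*)$] If $W\in\YY(X_i,X_j)$, $W\neq X_l$, and $d_W(X_i,X_l)>\theta$, then every $Y<W$ in $\YY(X_i,X_j)$ belongs to $E_i$.
\end{itemize}
Indeed, (\ref{eq:order}) gives $d_W(X_l,Y)=d_W(X_l,X_i)>\theta$. By (P2), $Y\neq X_l$. By (P3) and (\ref{eq:order}),
\[ d_Y(X_l,\cdot)=d_Y(W,\cdot)=d_Y(X_j,\cdot), \]
which proves $(*)$.

Every $W\in E_i$ satisfies the hypothesis of $(*)$, so $E_i$ is an initial segment of $\YY(X_i,X_j)$. By symmetry, $E_j$ is a final segment. Call the remaining members of $\YY(X_i,X_j)$ central.

If $W\neq X_l$ is central, then $d_W(X_i,X_j)>2\theta$, so at least one of $d_W(X_i,X_l)$ and $d_W(X_j,X_l)$ exceeds $\theta$. In the first case, $(*)$ shows that $W$ is the first central member. In the second case, it is the last. Allowing for $X_l$ itself, there are at most three central members.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:quasi}]
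Set $X_1=Z'$, $X_2=hZ'$, and $X_3=hh'Z'$, and write $q_{ij}=\lambda(I(X_i,X_j))$. By the invariance of itineraries,
\[ q(h)\,q(h')\,q(hh')^{-1}=q_{12}\,q_{23}\,q_{31}. \]
If two of the $X_i$ coincide, this product is trivial. Otherwise, Lemma~\ref{lem:tripod} shows that at most four consecutive pairs in $I(X_i,X_j)$ lie in neither $I_i$ nor $\overline{I_j}$. Thus
\[ q_{ij}=\lambda(I_i)\,v_{ij}\,\lambda(I_j)^{-1}, \]
where $v_{ij}$ is a word of length at most four. It follows that $q_{12}q_{23}q_{31}$ is conjugate to $v_{12}v_{23}v_{31}$, and so its norm is at most $12$.
\end{proof}

\section{Proof that $q$ Inverts $\rho$}\label{sec:inverse}

We prove Theorem~\ref{thm:inverse} in two steps. First, we compute the itinerary along a chain of subsurfaces with large projections. Second, we find such a chain from $Z'$ to $\rho(w)Z'$ and read off its word.

\subsection{Step 1: Itineraries of chains}

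\begin{lem}\label{lem:chain}
Let $Y_0,\ldots,Y_{l+1}\in\YY$. Suppose that $Y_j\neq Y_{j+1}$ and $\YY(Y_j,Y_{j+1})=\emptyset$ for $0\leq j\leq l$, and that
\[ t_j=d_{Y_j}(Y_{j-1},Y_{j+1})>T \quad\text{for } 1\leq j\leq l. \]
Then $I(Y_0,Y_{l+1})=(t_1,\ldots,t_l)$.
\end{lem}

\begin{proof}
We claim that if $i<j$, then $Y_i\neq Y_j$ and $d_{Y_j}(Y_i,\cdot)=d_{Y_j}(Y_{j-1},\cdot)$. This is clear for $j=i+1$. If it holds for some $j\leq l$, then $d_{Y_j}(Y_i,Y_{j+1})=t_j>\theta$, and (P2) and (P3) give the claim for $j+1$.

The same argument applies to the reversed chain. Together, the two statements give
\[ d_{Y_j}(Y_i,Y_m)=t_j \quad\text{whenever } i<j<m. \]
Hence $Y_1<\cdots<Y_l$ are members of $\YY(Y_0,Y_{l+1})$, and they contribute the numbers $t_1,\ldots,t_l$.

Suppose that $W$ is a further member, and let $j$ be the number of $Y_1,\ldots,Y_l$ that precede it. We have $d_W(Y_j,\cdot)=d_W(Y_0,\cdot)$, trivially if $j=0$ and by (\ref{eq:order}) otherwise. Likewise, $d_W(Y_{j+1},\cdot)=d_W(Y_{l+1},\cdot)$. Then $d_W(Y_j,Y_{j+1})=d_W(Y_0,Y_{l+1})>T$, contrary to the hypothesis.
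\end{proof}

\subsection{Step 2: Reading the word}

\begin{proof}[Proof of Theorem~\ref{thm:inverse}]
The case $w=1$ is clear, so let $w$ be a nontrivial reduced word. Expand $\rho(w)$, and combine the two powers of $f$ that meet between consecutive letters. Between $x_i^{\epsilon}$ and $x_j^{\epsilon'}$, where $\epsilon,\epsilon'\in\{\pm1\}$, the combined exponent is $(\epsilon i+\epsilon' j)p$. This is nonzero because $w$ is reduced, and its absolute value is at most $2rp$. We obtain
\[ \rho(w)=h_1h_2\cdots h_l, \]
where $l$ is odd, $h_j=f^{e_j}$ for odd $j$, $h_j=(f')^{e_j}$ for even $j$, and $|e_j|\geq p$ for all $j$.

Let $Z_j=Z$ for odd $j$ and $Z_j=Z'$ for even $j$, so that $h_jZ_j=Z_j$. Set $Y_0=Z'$, and set $Y_j=h_1\cdots h_{j-1}Z_j$ for $1\leq j\leq l+1$. Then $Y_{l+1}=\rho(w)Z'$, and for $1\leq j\leq l$ we have
\[ (Y_{j-1},Y_j,Y_{j+1})=h_1\cdots h_{j-1}\,(Z_{j-1},\,Z_j,\,h_jZ_{j-1}). \]
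Each consecutive pair in the chain is a translate of $\{Z,Z'\}$, so $\YY(Y_j,Y_{j+1})$ is empty by (\ref{eq:T}). Furthermore, $d_{Y_j}(Y_{j-1},Y_{j+1})$ equals $\alpha(e_j)$ for odd $j$ and $\alpha'(e_j)$ for even $j$. These numbers exceed $T$, and by Lemma~\ref{lem:chain} they form the itinerary $I(Z',\rho(w)Z')$.

Since $\alpha$ and $\alpha'$ are even, a letter $x_i$ of $w$ contributes the block
\[ \bigl(\alpha'(m_i),\ \alpha(n_i),\ \alpha'(p)\bigr), \]
and a letter $x_i^{-1}$ contributes the reverse of this block. The remaining terms, one between each pair of consecutive blocks and one at each end, belong to the list (\ref{eq:small}). The function $\lambda$ is trivial on every pair with an entry in that list. Each block therefore contributes exactly its own letter, and nothing else contributes. This proves that $q([\rho(w)])=w$.
\end{proof}

\end{document}
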